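\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Leb}{\operatorname{Leb}}

\begin{document}

\title{A connecting lemma for circle maps with breaks and its application to mode locking}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a quantitative connecting lemma for monotone families of circle homeomorphisms whose derivative has a logarithm of bounded variation. As an application, we show that for almost every parameter, either the rotation number is rational, or the map has no break point and preserves a square integrable density. Thus a single break forces mode locking almost everywhere, whatever the number and the sizes of the other breaks. In particular, almost every piecewise affine circle homeomorphism with a given number of breaks is Morse--Smale, and so is almost every direction on every dilation torus with a singular point. This settles the genus one case of a conjecture of S.~Ghazouani.
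\end{abstract}

\section{Introduction}

In 1961, V.~Arnold~\cite{Ar} studied families of circle maps of the form
\begin{equation}\label{eq:family}
f_s(x)=f(x)+s \pmod 1,\qquad s\in[0,1].
\end{equation}
A parameter is \emph{mode locked} if the rotation number of $f_s$ is rational. Arnold showed that when $f$ is an analytic diffeomorphism close to a rotation, the parameters which are not locked have positive Lebesgue measure. M.~Herman~\cite{He1} extended this to all $C^3$ diffeomorphisms, and M.~Tsujii~\cite{Ts} proved that for smooth families almost every unlocked parameter is smoothly linearizable. Singularities reverse the picture. Almost every parameter is locked for maps with a flat piece, by works of C.~Boyd~\cite{Boyd} and J.~Veerman~\cite{Ve}, and for maps with critical points, by a theorem of G.~\'Swi\k{a}tek~\cite{Sw}.

A milder singularity is a \emph{break}, that is, a jump of $\log f'$. K.~Khanin and E.~Vul~\cite{KV} proved that almost every parameter is locked for piecewise smooth maps with one break. D.~Khmelev~\cite{Kh} treated several breaks under a non-degeneracy hypothesis. The delicate case is when the jumps add up to zero, since they may then cancel under iteration. This case contains all piecewise affine homeomorphisms, which are the affine interval exchanges of genus one. I.~Liousse~\cite{Li1} showed that Morse--Smale dynamics is open and dense for transversely affine foliations of surfaces. S.~Ghazouani conjectured that it also has full measure, for affine interval exchanges and for directions on dilation surfaces, see~\cite{BFG,Gh}. In~\cite{Gh} he proved this for almost every piecewise affine circle homeomorphism with two breaks, using the Teichm\"uller flow on dilation tori. To our knowledge the piecewise affine case with three or more breaks has remained open.

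\medskip

In this paper we answer the question for any number of breaks, and for every family~\eqref{eq:family} rather than a typical one. The starting point is the $C^r$-connecting lemma for Lorenz attractors of Y.~Shi, X.~Tian and X.~Wang~\cite{STW}. They push the return map in one direction and follow the singular orbit as a function of the parameter. All returns then contribute to its velocity with the same sign, and the expansion of the Lorenz map drives it onto any prescribed target. A circle homeomorphism has no expansion, but the sign property survives, and it still bounds the push needed to make a connection.

Let $\T=\R/\Z$. A circle homeomorphism $f$ is of \emph{class $P$} if it has a lift
\[
F(x)=F(0)+\int_0^x e^{g(y)}\,dy,
\]
where $g$ is a right continuous function of bounded variation on $\T$. We write $dg$ for the signed measure with $dg((x,y])=g(y)-g(x)$. The \emph{breaks} of $f$ are the atoms of $dg$. There may be infinitely many of them.

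\begin{definition}\label{def:family}
Lifts $(F_s)_{s\in[0,1]}$ of homeomorphisms $f_s$ of class $P$, with $F_s'=e^{g_s}$, form a \emph{monotone family} if there are $\kappa>0$ and a finite measure $m$ on $\T$ such that
\begin{itemize}
\item[(M1)] $F_{s+t}(x)\ge F_s(x)+\kappa t$ for all $x\in\R$ and $0\le s\le s+t\le1$;
\item[(M2)] $|dg_s|\le m$ for all $s\in[0,1]$.
\end{itemize}
\end{definition}

The family~\eqref{eq:family} is monotone for every $f$ of class $P$, with $\kappa=1$ and $m=|dg|$. Denote by $\rho(s)$ the translation number of $F_s$ and put
\[
\Omega=\{s\in[0,1]:\rho(s)\notin\mathbb{Q}\}.
\]
For $s\in\Omega$, Denjoy's theorem gives a lift $H_s$ of a circle homeomorphism with $H_s\circ F_s=H_s+\rho(s)$. Let $p_n/q_n$ be the convergents of $\rho(s)$ and $\alpha_n=|q_n\rho(s)-p_n|$. For $x,y\in\R$ and $k\ge1$, define
\[
s_k(x,y)=\sup\{s\in[0,1]:F_s^k(x)\le y\},\qquad \sup\emptyset=0.
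\]
This is the parameter at which the $k$-th iterate of $x$ passes $y$. If the family is continuous and $0<s_k(x,y)<1$, then $x$ is connected to $y$ at this parameter.

\begin{theoremalph}\label{thm:A}
For every monotone family there are $C>0$ and $\lambda\in(0,1)$ with the following property. Let $s\in\Omega$, $n\ge1$, $j\ge2$ and $1\le k\le q_{n+1}$. Then for all $x,y\in\R$,
\[
|H_s(F_s^k(x))-H_s(y)|\le\alpha_{n+j}
\quad\Longrightarrow\quad
|s-s_k(x,y)|\le\frac{C\lambda^j}{k^2}.
\]
\end{theoremalph}

\begin{remark}
(1) Theorem~\ref{thm:A} follows from the more precise Theorem~\ref{thm:push}, in which the Cauchy--Schwarz inequality takes over the role that expansion plays in~\cite{STW}. Estimates of this type for closed orbits of diffeomorphisms are classical, see~\cite{He1,Ts}.

(2) We use the lemma in the opposite direction to~\cite{STW}. Two given points have only $O(k)$ connections of length $k$ on the circle. Since each close approach lies very near one of these parameters, close approaches are rare.
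\end{remark}

\subsection{Mode locking for maps with breaks}

At an irrational rotation number, breaks tend to make the invariant measure singular. A.~Dzhalilov and K.~Khanin~\cite{DK} proved this for one break, and A.~Dzhalilov, D.~Mayer and U.~Safarov~\cite{DMS} when the jumps have nonzero sum. When the sum is zero there are results under further hypotheses, such as bounded type, by I.~Liousse~\cite{Li2} and by A.~Adouani and H.~Marzougui~\cite{AM}. Some hypothesis is needed: A.~Teplinsky~\cite{Te} built a piecewise affine map with four breaks on distinct orbits whose invariant measure is absolutely continuous.

We show that almost every parameter in $\Omega$ has an absolutely continuous invariant measure. On the other hand, Theorem~\ref{thm:A} shows that for almost every such parameter the breaks cannot cancel. Together these give our main result.

\begin{theoremalph}\label{thm:B}
Let $(F_s)$ be a monotone family. For Lebesgue almost every $s\in[0,1]$, one of the following holds:
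\begin{itemize}
\item the rotation number $\rho(s)$ is rational;
\item $f_s$ has no break, and its invariant probability measure has a density in $L^2(\T)$.
\end{itemize}
In particular, if every $f_s$ has a break, then $\Leb(\Omega)=0$.
\end{theoremalph}

We call a homeomorphism of class $P$ \emph{Morse--Smale} if it has finitely many periodic orbits, at least one, and each of them avoids the breaks and has multiplier different from $1$.

\begin{corollary}\label{cor:MS}
\begin{enumerate}
\item If $f$ is of class $P$ and has a break, then $f+s$ is Morse--Smale for almost every $s$. This applies to every piecewise affine homeomorphism other than a rotation.
\item For every $d\ge2$, almost every orientation preserving piecewise affine circle homeomorphism with $d$ breaks is Morse--Smale. Here the maps are parametrized by the breaks and their images.
\end{enumerate}
\end{corollary}

The corresponding statement for every dilation torus with a singular point is Theorem~\ref{thm:tori} in the Appendix.

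\begin{remark}
The hypotheses of Definition~\ref{def:family} cannot simply be dropped. A piecewise affine map with two breaks, one of which is sent to the other, is conjugate to a rotation, and the rotation number is irrational for almost all slopes~\cite{Bo2}.
\end{remark}

\begin{remark}
The plan of the proof is analogous to S.~Kotani's theory of ergodic Schr\"odinger operators~\cite{Ko}, and to the theorem of D.~Damanik and R.~Killip~\cite{DaK} that a discontinuity of the potential rules out absolutely continuous spectrum. No result of that theory is used. Our proof needs a real valued rotation number and Denjoy's inequality, so it does not settle Ghazouani's conjecture in higher genus.
\end{remark}

\subsection*{Organization of the paper}
Section~\ref{sec:pre} collects the classical facts that we use. Theorem~\ref{thm:A} is proved in Section~\ref{sec:connect}. In Section~\ref{sec:lock} we study the invariant measures along the family and deduce Theorem~\ref{thm:B} and Corollary~\ref{cor:MS}. Appendix~\ref{app:tori} deals with dilation tori.

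\section{Preliminary}\label{sec:pre}

Throughout the paper a monotone family is fixed and $V=m(\T)$. The length of an interval $J$ is $|J|$, and $\|z\|$ is the distance from $z$ to $\Z$. When $s\in\Omega$ is fixed, we write $f,F,g,H,\rho$ for $f_s,F_s,g_s,H_s,\rho(s)$.

\subsection{Denjoy theory}

\begin{theorem}[Denjoy, see {\cite[Chapter VI]{He2}}]\label{thm:Denjoy}
Let $f$ be of class $P$, with irrational rotation number and $|dg|(\T)\le V$. Then $f$ is topologically conjugate to a rotation, and for every $n\ge1$,
\[
e^{-V}\le (f^{q_n})'\le e^{V}\qquad\text{almost everywhere.}
\]
\end{theorem}

Hence $f$ is uniquely ergodic, with invariant measure $\mu=dH$. We put $d_\mu(x,y)=\|H(x)-H(y)\|$, which is an $f$-invariant metric on $\T$. For $n\ge1$, the theory of continued fractions gives $\alpha_n=\|q_n\rho\|$ and
\begin{equation}\label{eq:cf}
\frac1{2q_{n+1}}<\alpha_n<\frac1{q_{n+1}},\qquad
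2\alpha_{n+2}<\alpha_n,\qquad
\|k\rho\|\ge\alpha_n\ \text{ for }0<|k|<q_{n+1}.
\end{equation}
For $x\in\R$, define
\[
J_n^+(x)=H^{-1}\big([H(x),H(x)+\alpha_n]\big),\qquad
J_n^-(x)=H^{-1}\big([H(x)-\alpha_n,H(x)]\big).
\]
Then $F(J_n^\pm(x))=J_n^\pm(F(x))$. By~\eqref{eq:cf}, any $q_{n+1}$ consecutive iterates of $J_n^+(x)$, or of $J_n^-(x)$, have disjoint interiors in $\T$.

\begin{lemma}\label{lem:decay}
Let $\lambda=(1+e^{-V})^{-1/2}$. For all $x\in\R$, $n\ge1$ and $j\ge0$,
\[
|J^\pm_{n+j}(x)|\le\lambda^{j-1}|J^\pm_n(x)|.
\]
\end{lemma}

\begin{proof}
Let $x'$ be the endpoint of $J^\pm_{n+2}(x)$ other than $x$. Since $2\alpha_{n+2}<\alpha_n$, the adjacent intervals $J^\pm_{n+2}(x)$ and $J^\pm_{n+2}(x')$ both lie in $J^\pm_n(x)$. On the circle, the second is the image of the first under $f^{q_{n+2}}$ or its inverse. Theorem~\ref{thm:Denjoy} gives
\[
|J_n^\pm(x)|\ge(1+e^{-V})\,|J_{n+2}^\pm(x)|.
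\]
Apply this inequality $\lfloor j/2\rfloor$ times.
\end{proof}

\subsection{Two facts from measure theory}

\begin{theorem}[L\'evy~\cite{Le}]\label{thm:Levy}
For almost every real number, $\frac1n\log q_n$ converges to $\pi^2/(12\log2)$. In particular, $q_n\le e^{2n}$ for all large $n$.
\end{theorem}

\begin{theorem}[Serrin--Varberg~\cite{SV}]\label{thm:SV}
Let $u$ be a real function on an interval which is differentiable at every point of a set $E$. Then $u(E)$ is a null set if and only if $u'=0$ almost everywhere on $E$.
\end{theorem}

\section{A connecting lemma for monotone families}\label{sec:connect}

The next statement measures how far an orbit moves when the parameter is pushed.

\begin{theorem}[Theorem~\ref{thm:A} revisited]\label{thm:push}
Let $s\in\Omega$, $x\in\R$, $n\ge1$ and $1\le k\le q_{n+1}$. Put
\[
S^\pm(x)=\sum_{i=1}^k\frac1{|J_n^\pm(F_s^i(x))|}.
\]
Then $S^\pm(x)\ge k^2$. Moreover, for every $t>0$ with $s\pm t\in[0,1]$,
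\begin{equation}\label{eq:push}
\pm\big(F^k_{s\pm t}(x)-F^k_s(x)\big)\ \ge\
\min\big\{1,\ \kappa e^{-V}t\,S^\pm(x)\big\}\cdot|J_n^\pm(F^k_s(x))|.
\end{equation}
\end{theorem}

\begin{proof}
We treat the sign $+$; the other case is symmetric. Write
\[
x_i=F_s^i(x),\qquad y_i=F_{s+t}^i(x),\qquad J_i=J_n^+(x_i),\qquad r_i=\frac{y_i-x_i}{|J_i|}.
\]
The arcs $J_1,\dots,J_k$ have disjoint interiors in $\T$, so their lengths add up to at most $1$. The Cauchy--Schwarz inequality gives $S^+(x)\ge k^2$.

By (M1) we have $y_{i+1}\ge F_s(y_i)+\kappa t$, and hence $r_i\ge0$ for all $i$. If $r_i\ge1$ for some $i\le k$, then $y_i$ is at or beyond the right endpoint of $J_i$. The same then holds at all later times, so $r_k\ge1$ and~\eqref{eq:push} follows.

Otherwise $y_i\in J_i$ for $0\le i\le k$. Let $v_i$ be the $m$-measure of the interior of $J_i$. By (M2), the oscillation of $g$ on this interior is at most $v_i$. Therefore
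\[
\frac{F_s(y_i)-F_s(x_i)}{|J_{i+1}|}\ge e^{-v_i}\,\frac{y_i-x_i}{|J_i|},
\qquad\text{and so}\qquad
r_{i+1}\ge e^{-v_i}r_i+\frac{\kappa t}{|J_{i+1}|}.
\]
All the terms are nonnegative, so no return can undo the effect of an earlier one. The interiors of $J_0,\dots,J_{k-1}$ are disjoint, whence $v_0+\dots+v_{k-1}\le V$. Starting from $r_0=0$, we obtain $r_k\ge\kappa e^{-V}t\,S^+(x)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Take $\lambda$ from Lemma~\ref{lem:decay}, and put $C=2e^V/(\kappa\lambda)$ and $t=C\lambda^j/k^2$. Then
\[
\kappa e^{-V}t\,S^\pm(x)\ge2\lambda^{j-1}.
\]
Let $w=F_s^k(x)$ and suppose first that $y\ge w$. Then $s_k(x,y)\ge s$ and $y\in J^+_{n+j}(w)$. Since $j\ge2$, Lemma~\ref{lem:decay} gives
\[
y-w\le\lambda^{j-1}|J_n^+(w)|<\min\{1,2\lambda^{j-1}\}\,|J_n^+(w)|.
\]
If $s+t\le1$, then~\eqref{eq:push} yields $F^k_{s+t}(x)>y$, so $s_k(x,y)\le s+t$. If $s+t>1$, this bound is trivial.

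If $y<w$, then $s_k(x,y)\le s$, and the same argument with the sign $-$ gives $s_k(x,y)\ge s-t$.
\end{proof}

\section{Mode locking for monotone families}\label{sec:lock}

This section is devoted to Theorem~\ref{thm:B} and Corollary~\ref{cor:MS}. The function $\rho$ is non-decreasing, so by Lebesgue's theorem it has a finite derivative almost everywhere.

\subsection{Invariant densities}

The lower bound in the next proposition is known for diffeomorphisms, see~\cite{Ts,Ma}. For us the main point is the second assertion.

\begin{proposition}\label{prop:density}
Let $s\in\Omega\cap(0,1)$ be a point where $\rho$ has a finite derivative. Then $\rho'(s)\ge\kappa e^{-V}/2$, and the invariant measure $\mu$ of $f_s$ has a density in $L^2(\T)$.
\end{proposition}

\begin{proof}
Let $n$ be large and $q=q_{n+1}$. Let $S(x)$ be the sum $S^+(x)$ of Theorem~\ref{thm:push} with $k=q$.

\begin{claim}\label{clm:rho}
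If $s+t\le1$ and $\kappa e^{-V}t\,S(x)\ge1$ for every $x\in\R$, then
\[
\rho(s+t)-\rho(s)\ge\frac1{2q^2}.
\]
\end{claim}

\begin{proof}[Proof of the claim]
By~\eqref{eq:push}, we have $H(F^q_{s+t}(x))\ge H(x)+q\rho(s)+\alpha_n$ for every $x$. Iterate this inequality. As $H-\mathrm{id}$ is bounded, we get $q\rho(s+t)\ge q\rho(s)+\alpha_n$. Finally $\alpha_n>1/(2q)$ by~\eqref{eq:cf}.
\end{proof}

Since $S(x)\ge q^2$, the claim applies to $t=e^V/(\kappa q^2)$. Letting $n\to\infty$ gives the lower bound on $\rho'(s)$.

Now fix $A>\rho'(s)$ and take $t=1/(4Aq^2)$. For large $n$ we have $\rho(s+t)-\rho(s)\le1/(4q^2)$. By the claim, there is a point $x$, depending on $n$, such that
\[
S(x)\le Bq^2,\qquad B=4Ae^V/\kappa.
\]
Let $J_i$ be the projection of $J_n^+(F^i(x))$ to $\T$, and consider the probability density
\[
h_n=\frac1q\sum_{i=1}^q\frac{\mathbf 1_{J_i}}{|J_i|}.
\]
The arcs have disjoint interiors, so $\int h_n^2=S(x)/q^2\le B$.

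The lengths $|J_i|$ tend to $0$ uniformly as $n\to\infty$, and $f$ is uniquely ergodic. Hence $\int\psi h_n\to\int\psi\,d\mu$ for every continuous function $\psi$. It follows that $|\int\psi\,d\mu|\le\sqrt B\,\|\psi\|_{L^2}$, so $\mu$ has a density in $L^2(\T)$.
\end{proof}

\begin{corollary}\label{cor:typical}
For almost every $s\in\Omega$, the denominators of $\rho(s)$ satisfy $q_n\le e^{2n}$ for all large $n$.
\end{corollary}

\begin{proof}
Let $E$ be the set of $s\in\Omega\cap(0,1)$ at which $\rho$ is differentiable and the conclusion fails. By Theorem~\ref{thm:Levy}, $\rho(E)$ is null. By Theorem~\ref{thm:SV}, $\rho'=0$ almost everywhere on $E$. But $\rho'>0$ on $E$ by Proposition~\ref{prop:density}, so $E$ is null.
\end{proof}

\subsection{Isolated orbits}

We now show that, at infinitely many scales, the orbit of a given point stays away from the rest of the measure $m$. The following notion is a weighted, one-point version of M.~Boshernitzan's separation condition for interval exchanges~\cite{Bo1}. For $s\in\Omega$ and $c\in\T$, put
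\[
W(n,\varepsilon)=\big\{y\in\T:\ d_\mu(y,f^k(c))\le\varepsilon\ \text{ for some }|k|<q_{n+1}\big\}.
\]

\begin{definition}\label{def:isolated}
The point $c$ is \emph{isolated} for $f_s$ if for every $\eta>0$ there is $\delta>0$ such that, for infinitely many $n$, some $\varepsilon\in[\delta/q_{n+1},\alpha_n]$ satisfies
\[
m\big(W(n,\varepsilon)\setminus\{c\}\big)<\eta.
\]
\end{definition}

\begin{proposition}\label{prop:isolated}
Every point $c\in\T$ is isolated for $f_s$ for almost every $s\in\Omega$.
\end{proposition}

\begin{proof}
We identify $\T$ with $[0,1)$. For $r\ge2$ and $s\in\Omega$, put
\[
b_{n,r}(s)=m\big(W(n,\alpha_{n+r})\setminus\{c\}\big).
\]

\begin{claim}\label{clm:mean}
For almost every $s\in\Omega$,
\[
\lim_{r\to\infty}\ \liminf_{N\to\infty}\ \frac1N\sum_{n=1}^N b_{n,r}(s)=0.
\]
\end{claim}

\begin{proof}[Proof of the claim]
With $C$ and $\lambda$ from Theorem~\ref{thm:A}, define
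\[
\Phi_r(u)=\#\{j\ge r:\ u\le C\lambda^j\}.
\]
For every $a\in\R$ and $k\ge1$,
\begin{equation}\label{eq:Phi}
\int_\R\Phi_r\big(k^2|s-a|\big)\,ds=\frac{2C\lambda^r}{(1-\lambda)k^2}.
\end{equation}
Fix $s\in\Omega$, $k\ge1$ and $x,y\in\R$. We first show that
\begin{equation}\label{eq:count}
\#\big\{n\ge1:\ k<q_{n+1},\ |H(F^k(x))-H(y)|\le\alpha_{n+r}\big\}
\le\Phi_r\big(k^2|s-s_k(x,y)|\big).
\end{equation}
Let $n_0$ be the least $n\ge1$ with $k<q_{n+1}$. For each $n$ counted on the left, apply Theorem~\ref{thm:A} at level $n_0$ with $j=n-n_0+r$. It gives $k^2|s-s_k(x,y)|\le C\lambda^j$. Distinct values of $n$ give distinct values $j\ge r$, which proves~\eqref{eq:count}.

Since $F_0\le F_s\le F_1$, there is $L\ge1$ with $|F_s(x)-x|\le L$ for all $s$ and $x$. Let $y\in W(n,\alpha_{n+r})$. Either $d_\mu(y,c)\le\alpha_{n+r}$, or there are $1\le k<q_{n+1}$ and $p\in\Z$ such that one of the inequalities
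\[
|H(F^k(c))-H(y+p)|\le\alpha_{n+r},\qquad
|H(F^k(y))-H(c+p)|\le\alpha_{n+r}
\]
holds. In both cases $|p|\le Lk+2$. This leads us to define, for all $s\in[0,1]$,
\begin{align*}
G_{N,r}(s)=\sum_{1\le k\le e^{2N+2}}\ \sum_{|p|\le Lk+2}\ \int
\Big[&\Phi_r\big(k^2|s-s_k(c,y+p)|\big)\\
&+\Phi_r\big(k^2|s-s_k(y,c+p)|\big)\Big]\,dm(y).
\end{align*}
The function $s_k$ is monotone in each variable, so the integrand is measurable in $(s,y)$. If $s\in\Omega$ and $q_{N+1}\le e^{2N+2}$, then~\eqref{eq:count} gives
\begin{equation}\label{eq:sum}
\sum_{n=1}^N b_{n,r}(s)\le G_{N,r}(s)+\sum_{n=1}^N m\big\{y:\ 0<d_\mu(y,c)\le\alpha_{n+r}\big\}.
\end{equation}
The punctured balls on the right decrease to the empty set, so the last sum is $o(N)$.

For each $k$ there are at most $7Lk$ values of $p$. Hence, by~\eqref{eq:Phi},
\[
\int_0^1G_{N,r}(s)\,ds\le\frac{28\,CLV\lambda^r}{1-\lambda}\sum_{k\le e^{2N+2}}\frac1k\le C_1\lambda^rN,
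\]
with $C_1$ independent of $N$ and $r$. Put $G_r=\liminf_N G_{N,r}/N$. Fatou's lemma gives $\int G_r\le C_1\lambda^r$. Thus $\sum_rG_r$ is integrable, and $G_r\to0$ almost everywhere. The claim follows from~\eqref{eq:sum} and Corollary~\ref{cor:typical}.
\end{proof}

Let $s$ satisfy the conclusions of Claim~\ref{clm:mean} and Corollary~\ref{cor:typical}, and let $\eta>0$. There is $r\ge2$ such that $\sum_{n\le N}b_{n,r}(s)<\eta N/4$ for infinitely many $N$. For these $N$, fewer than $N/4$ indices $n\le N$ have $b_{n,r}(s)\ge\eta$. Moreover, for large $N$,
\[
\sum_{n=1}^N\log\frac{q_{n+r+1}}{q_{n+1}}\le r\log q_{N+r+1}\le2r(N+r+1).
\]
So for large $N$, fewer than $N/2$ indices $n\le N$ have $q_{n+r+1}>e^{5r}q_{n+1}$. Therefore infinitely many $n$ satisfy both
\[
b_{n,r}(s)<\eta\qquad\text{and}\qquad q_{n+r+1}\le e^{5r}q_{n+1}.
\]
For such $n$, \eqref{eq:cf} gives $\alpha_{n+r}\ge e^{-5r}/(2q_{n+1})$. Definition~\ref{def:isolated} thus holds with $\varepsilon=\alpha_{n+r}$ and $\delta=e^{-5r}/2$.
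\end{proof}

\subsection{Isolated breaks and invariant measures: a criterion}

The next proposition plays the role of the singularity theorems of~\cite{DK,DMS,Li2,AM}. As in those works, one shows that a jump remains visible in the derivatives of high iterates. No condition on the sum of the jumps is needed here.

\begin{proposition}\label{prop:criterion}
Let $s\in\Omega$. If a break $c$ of $f_s$ is isolated, then the invariant measure of $f_s$ is not absolutely continuous.
\end{proposition}

\begin{proof}
Assume that $\mu=h\,dx$ with $h$ a Borel function. The invariance of $\mu$ gives $h(f(x))e^{g(x)}=h(x)$ almost everywhere. Also $0<h<\infty$ on a set of full $\mu$-measure. We pass to the coordinate $z=H(x)$, in which $\mu$ is Lebesgue measure, and put
\[
\varphi=g\circ H^{-1},\qquad U=\log h\circ H^{-1}.
\]
Then $U$ is measurable and finite almost everywhere, and
\begin{equation}\label{eq:cob}
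\varphi(z)=U(z)-U(z+\rho)\qquad\text{for almost every }z\in\T.
\end{equation}

Let $\sigma=dg(\{c\})\ne0$ and $\eta=|\sigma|/3$. Take $\delta$, $n$ and $\varepsilon$ from Definition~\ref{def:isolated}, and write $q=q_{n+1}$. Consider
\[
D(z)=\sum_{k=0}^{q-1}\big(\varphi(z+k\rho+\varepsilon)-\varphi(z+k\rho)\big).
\]
We estimate the measure of $\{|D|>2\eta\}$ in two ways.

By~\eqref{eq:cob}, we have $D(z)=\Delta(z)-\Delta(z+q\rho)$ almost everywhere, where $\Delta(z)=U(z+\varepsilon)-U(z)$. Hence
\begin{equation}\label{eq:upper}
\Leb\{|D|>2\eta\}\le2\Leb\big\{z:\ |U(z+\varepsilon)-U(z)|>\eta\big\}.
\end{equation}
By Lusin's theorem, the right hand side tends to $0$ as $\varepsilon\to0$.

For the second estimate, note that $\varepsilon\le\alpha_n$. By~\eqref{eq:cf}, the arcs $(z+k\rho,z+k\rho+\varepsilon]$ with $0\le k<q$ are pairwise disjoint. Denote their union by $I(z)$. Then
\[
D(z)=dg\big(H^{-1}(I(z))\big).
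\]
The set $X=\{z:H(c)\in I(z)\}$ is a union of $q$ disjoint arcs of length $\varepsilon$, so $\Leb(X)=q\varepsilon\ge\delta$.

Let $z\in X$, and let $H(c)$ belong to the arc of index $k_0$. Every point of the arc of index $k$ is within $\varepsilon$ of $H(c)+(k-k_0)\rho$. Therefore $c\in H^{-1}(I(z))\subset W(n,\varepsilon)$. By (M2),
\[
|D(z)-\sigma|\le m\big(W(n,\varepsilon)\setminus\{c\}\big)<\eta.
\]
So $|D|>2\eta$ on $X$, and the left hand side of~\eqref{eq:upper} is at least $\delta$. Since $n$ can be taken arbitrarily large and $\varepsilon\le\alpha_n\to0$, this is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B} and Corollary~\ref{cor:MS}}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The measure $m$ has at most countably many atoms. By Propositions~\ref{prop:density} and~\ref{prop:isolated}, for almost every $s\in\Omega$ the invariant measure of $f_s$ has a density in $L^2(\T)$, and every atom of $m$ is isolated for $f_s$. For such $s$, Proposition~\ref{prop:criterion} shows that no atom of $m$ is a break of $f_s$. By (M2), every break of $f_s$ is an atom of $m$. So $f_s$ has no break.
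\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:MS}]
Let $F_s=F+s$. By Theorem~\ref{thm:B}, $f_s$ has a periodic orbit for almost every $s$.

Fix $p\in\Z$ and $q\ge1$. The function $s\mapsto F_s^q(x)$ is continuous and increases at rate at least $1$. So for each $x$ there is a unique $\tau(x)\in\R$ with $F^q_{\tau(x)}(x)=x+p$, and
\[
|\tau(y)-\tau(x)|\le|F^q_{\tau(x)}(y)-y-p|\qquad\text{for all }x,y\in\R.
\]
If a periodic orbit of $f_s$ of type $(p,q)$ contains a break $c$, then $s=\tau(c)$. This happens for at most countably many $s$. If the orbit of a periodic point $x$ of this type avoids the breaks and has multiplier $1$, then $s=\tau(x)$, and the inequality above gives $\tau'(x)=0$. By Theorem~\ref{thm:SV}, these parameters form a null set.

We discard these sets for all $p$ and $q$. For the remaining locked parameters, the periodic points form a compact set of isolated points, hence a finite set. This proves the first item.

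Adding $s$ to a piecewise affine map keeps its breaks and rotates their images. So the second item follows from the first by Fubini's theorem.
\end{proof}

\appendix
\section{Appendix: Dilation tori}\label{app:tori}

A \emph{dilation torus} is a two dimensional torus with a finite set $\Sigma$ of singular points and an atlas on the complement of $\Sigma$ whose transition maps are $z\mapsto az+b$, with $a>0$ and $b\in\mathbb C$. Near a singular point, the structure is that of a neighborhood of $0\in\mathbb C$, slit along a ray and reglued by $z\mapsto az$ with $a\ne1$. The direction of the ray may be chosen freely. The lines of a direction $\theta$ form an oriented topological foliation $\mathcal F_\theta$ of the whole torus, whose leaves continue through $\Sigma$.

We use two classical properties of oriented foliations of the torus, see~\cite{HH}. The union of the closed leaves is closed. If there is no closed leaf, then there is a simple closed transversal which meets every half leaf.

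\begin{theorem}\label{thm:tori}
On every dilation torus with $\Sigma\ne\emptyset$, almost every direction is Morse--Smale in the following sense: $\mathcal F_\theta$ has a closed leaf, and every closed leaf avoids $\Sigma$ and has linear holonomy different from $1$.
\end{theorem}

\begin{proof}
The direction of a straight segment with endpoints in $\Sigma$ and interior in the complement of $\Sigma$ is determined by its homotopy class. We discard these countably many directions.

For the remaining ones, closed leaves avoid $\Sigma$ and have affine return maps. The union of the closed leaves with trivial holonomy is then open. It is also closed, because an affine map whose fixed points accumulate is the identity. It misses $\Sigma$, so it is empty. It remains to find a closed leaf for almost every direction.

Let $\theta_0$ be a remaining direction with no closed leaf. Take a smooth simple closed transversal $\Gamma$ which avoids $\Sigma$ and meets every half leaf. The singular points lie on distinct leaves. So we can slide disjoint short arcs of $\Gamma$ forward along the leaves until $\Gamma$ passes through every singular point. At each of these points we put the slit along the outgoing ray of direction $\theta_0$, and we take $\Gamma$ and its parametrization smooth in the slit chart.

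For $\theta$ in a closed interval around $\theta_0$, the curve $\Gamma$ is still a global transversal. Let $f_\theta$ be the return map to $\Gamma$. A leaf which arrives at $\Gamma$ near a singular point does not cross the slit on its way in. A leaf which leaves $\Gamma$ near a singular point is described by one of two charts, according to the side on which it starts, and these charts differ by the factor $a$.

Hence $f_\theta(x)$ is smooth in $(x,\theta)$ on each closed arc of $\Gamma$ between consecutive singular points, and $\log f_\theta'$ jumps by $\pm\log a\ne0$ at each singular point. Thus (M2) holds, with $m$ a multiple of the sum of Lebesgue measure and the Dirac masses at $\Sigma$.

In a developing chart along a leaf segment, turning the direction moves the endpoint sideways at a speed equal to the length of the segment. By compactness, $\partial_\theta f_\theta$ is bounded away from $0$ and has constant sign. So (M1) holds after an affine change of the parameter $\theta$.

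By Theorem~\ref{thm:B}, almost every $f_\theta$ in this interval has a periodic point, which gives a closed leaf of $\mathcal F_\theta$. The interiors of countably many such intervals cover all the directions $\theta_0$ under consideration. This completes the proof.
\end{proof}

\end{document}
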